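# A uniformly sharpened Sobolev inequality on the Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to an absolute factor, the best stability constant for the sharp fractional Sobolev inequalities of Frank and Lieb on the Heisenberg group. It is comparable to $s/Q$, for every homogeneous dimension $Q$ and every order $0<s<Q/2$. The same holds on $\mathbb R^n$, uniformly in $s$ and $n$. The proofs take place on the conformal compactification and need neither rearrangements nor geometric flows.

## 1. Introduction

Let $\mathbb G$ be either the Heisenberg group $\mathbb H^n=\mathbb C^n\times\mathbb R$, with $Q=2n+2$ and $|(z,t)|=(|z|^4+t^2)^{1/4}$, or the space $\mathbb R^n$, with $Q=n$. Here $n\ge1$, and functions are real-valued unless we say otherwise. For $0<s<Q/2$, let $\mathcal L_s$ be the conformally invariant operator of order $2s$. Up to a positive constant, it is the inverse of convolution with $|x|^{2s-Q}$. On $\mathbb R^n$ it is $(-\Delta)^s$, and on $\mathbb H^n$ the operator $\mathcal L_1$ is the sub-Laplacian; see [BFM13]. Writing $\|u\|_{\dot H^s}^2=\int u\,\mathcal L_su$, the Sobolev inequality reads

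$$
\mathcal S\|u\|_p^2\le\|u\|_{\dot H^s}^2,\qquad p=\frac{2Q}{Q-2s}.\tag{1.1}
$$

The optimal constant $\mathcal S$ and the extremizers were found by Lieb [Lie83] on $\mathbb R^n$. On $\mathbb H^n$ they were found by Jerison and Lee [JL88] for $s=1$, and by Frank and Lieb [FL12a] for all $s$. The set $\mathbf M$ of extremizers consists of the multiples of the translates and dilates of

$$
\big((1+|z|^2)^2+t^2\big)^{-\frac{Q-2s}4}\ \text{ on }\mathbb H^n,\qquad(1+|x|^2)^{-\frac{Q-2s}2}\ \text{ on }\mathbb R^n.
$$

With $\mathrm d(u,\mathbf M)=\inf_{v\in\mathbf M}\|u-v\|_{\dot H^s}$, our main result is the following.

**Theorem 1.1.** *There is an absolute constant $c>0$ such that, for both choices of $\mathbb G$, all $n\ge1$, all $0<s<Q/2$ and all $u\in\dot H^s$,*

$$
c\,\frac sQ\,\mathrm d(u,\mathbf M)^2\le\|u\|_{\dot H^s}^2-\mathcal S\|u\|_p^2\le\mathrm d(u,\mathbf M)^2.
$$

*For each $n$ and $s$, the lower bound is false with $4$ in place of $c$.*

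The upper bound and the last assertion are known and simple. The content of the theorem is the lower bound.

Answering a question of Brezis and Lieb [BL85], Bianchi and Egnell [BE91] proved a lower bound of this form on $\mathbb R^n$ for $s=1$. Chen, Frank and Weth [CFW13] extended it to all $s$. The Heisenberg analogues are due to Loiudice [Loi05] and to Liu and Zhang [LZ15]. All these proofs rely on compactness and give no information on the constant.

Dolbeault, Esteban, Figalli, Frank and Loss [DEFFL25] obtained the correct order $1/n$ on $\mathbb R^n$ for $s=1$, by means of a rearrangement flow. Chen, Lu and Tang [CLT24, CLTa, CLTb] treated the other Euclidean orders, finding the correct behaviour as $n\to\infty$ with $s$ fixed and as $s\to0$. Rearrangement is unavailable on $\mathbb H^n$. Chen, Lu, Tang and Wang [CLTW] replaced it by the CR Yamabe flow and so settled the case $s=1$. They left the other orders open, for want of a suitable flow.

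Theorem 1.1 resolves this problem for every $s$. To our knowledge, the uniformity over the whole range $0<s<Q/2$ is new also on $\mathbb R^n$.

The dual of (1.1) is the Hardy–Littlewood–Sobolev inequality

$$
I[f]:=\iint\frac{f(x)f(y)}{|x^{-1}y|^{Q-2s}}\,dx\,dy\le\mathcal C\|f\|_{p'}^2.
$$

We let $\mathcal C$ denote its optimal constant and $\mathbf M_*$ its set of extremizers.

**Theorem 1.2.** *With the same constant $c$, for all $f\in L^{p'}(\mathbb G)$,*

$$
\|f\|_{p'}^2-\mathcal C^{-1}I[f]\ge c\,\frac{s(Q-2s)}{Q^2}\inf_{h\in\mathbf M_*}\|f-h\|_{p'}^2.
$$

We follow the scheme by which Negro [Neg18] sharpened the Strichartz inequality for the wave equation. A conformal compactification turns the extremizer into a constant, and spherical harmonics then reveal a spectral gap. The Cayley transform, introduced in the third section, takes the place of the Penrose transform.

In [Neg18] the step from local to global uses a profile decomposition, and the constant is lost there. We use the compactification a second time instead. The coordinate functions of the sphere are bounded multipliers whose effect on each harmonic can be computed. Frank and Lieb [FL12a, FL12b], building on ideas of Hersch and of Chang and Yang, used them to identify extremizers. In the fourth section we apply them to constrained and penalized problems, and this replaces the flows.

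The local bounds are proved in the second section, in an abstract setting. The fifth section contains the deduction of the two theorems, and an application to the logarithmic Hardy–Littlewood–Sobolev inequality.

## 2. Abstract local bounds

In this section $X$ is a probability space and $\bar f=\int f$. The letter $C$ denotes absolute constants. For $2<p<\infty$ we write

$$
m=p',\qquad\lambda=m-1=\frac1{p-1},\qquad\sigma=2-m=1-\lambda.
$$

We call an operator $K$ on $L^2(X)$ *admissible for $p$* if it is symmetric and nonnegative definite, it preserves positivity, $K1=1$, and

$$
K[f]:=\int fKf\le\|f\|_m^2.\tag{2.1}
$$

The associated bilinear form $K(\cdot,\cdot)$ then extends to $L^m$.

Let $\Pi$ be the orthogonal projection onto a finite-dimensional space of bounded functions containing the constants, and let $\Pi^\perp=1-\Pi$. We assume that $\Pi$ commutes with $K$ and that

$$
K\ge\lambda\ \text{ on the range of }\Pi,\qquad K\le\lambda\Big(1-\frac\sigma3\Big)\ \text{ on the range of }\Pi^\perp.\tag{2.2}
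$$

Finally, we fix the number $L=1920$.

**Proposition 2.1.** *There is an absolute constant $\varepsilon_1\in(0,1)$ with the following property. Let $K$ be admissible for $p$ and satisfy (2.2). Let $f=1+g\in L^m$ with $\Pi g=0$, and set $E=\|f\|_m^2-1$. Then*

$$
K[g]\le\Big(1-\frac\sigma{12}\Big)E
$$

*in each of the following cases.*

*(i) $p\le4$ and $E\le\varepsilon_1$.*

*(ii) $p\ge4$ and $pE\le\varepsilon_1$.*

*(iii) $p\ge4L$, $E\le\varepsilon_1$, and there is an operator $\tilde K$, admissible for $p/L$, such that $K[\Pi^\perp h]\le4L^{-2}\tilde K[h-\bar h]$ for all bounded $h$.*

The idea of cutting $g$ according to its size comes from [DEFFL25], and it was used on the dual side in [CLTb]. Case (iii) is modelled on the level-$k$ inequalities of Boolean analysis [O'D14].

*Proof.* Let $\Phi_m(t)=|1+t|^m-1-mt$. Since $\bar g=0$ and $2/m\ge1$,

$$
E=\Big(1+\int\Phi_m(g)\Big)^{2/m}-1\ge\frac2m\int\Phi_m(g).\tag{2.3}
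$$

For $t\ge0$, define $\psi$ by $\psi(0)=\psi'(0)=0$ and $\psi''(t)=2\lambda(1+t)^{-\sigma}$. As $\frac2m\Phi_m''(t)=2\lambda|1+t|^{-\sigma}$, we have $\frac2m\Phi_m(t)\ge\psi(|t|)$. Hence $\int\psi(|g|)\le E$.

Let $g_1$ be the truncation of $g$ to $[-\frac1{12},\frac1{12}]$, and let $g_2=g-g_1$. We set

$$
A=\|g_1\|_2,\quad B=\|g_2\|_m,\quad Z=\int g_1g_2=\tfrac1{12}\|g_2\|_1,\quad W=\int\min\{g_2^2,|g_2|^m\}.
$$

Taylor's formula for $\psi$, first at $0$ and then at $|g_1|$, gives

$$
\psi(|g|)\ge\lambda\big(\tfrac{13}{12}\big)^{-\sigma}(g_1^2+2g_1g_2)+\lambda(2+|g_2|)^{-\sigma}g_2^2.
$$

Integrating,

$$
E\ge\lambda\big(\tfrac{13}{12}\big)^{-\sigma}(A^2+2Z)+\lambda3^{-\sigma}W.\tag{2.4}
$$

*Case (i).* Here $\sigma\le\frac23$ and $\lambda\ge\frac13$. Put $\omega=\lambda(1-\frac\sigma{12})^2$. We have $(\frac{13}{12})^{-\sigma}\ge1-\frac\sigma{12}$, and $1-x\ge e^{-2x}$ on $[0,\frac23]$. So (2.4) implies

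$$
\Big(1-\frac\sigma{12}\Big)E\ge\omega(A^2+2Z)+e^{-4\sigma}W.\tag{2.5}
$$

We now bound $K[g]$ from above. Since $\Pi g_1=-\Pi g_2$, (2.1) and (2.2) give $\|\Pi g_1\|_2^2\le\lambda^{-1}K[g_2]\le3B^2$. Moreover $K\le1$ and $1-\lambda(1-\frac\sigma3)\le2\sigma$. Therefore

$$
K[g_1]\le\lambda\Big(1-\frac\sigma3\Big)A^2+6\sigma B^2\le\Big(\omega-\frac\sigma{18}\Big)A^2+6\sigma B^2.
$$

The cross term satisfies $K(g_1,g_2)\le Z$, because $|Kg_1|\le\frac1{12}$. It also satisfies $K(g_1,g_2)\le AB$, by Cauchy–Schwarz. We average these two bounds with weights $\omega$ and $1-\omega\le2\sigma$, obtaining

$$
2K(g_1,g_2)\le2\omega Z+4\sigma AB\le2\omega Z+\frac\sigma{18}A^2+72\sigma B^2.
$$

Together with $K[g_2]\le B^2$, this yields

$$
K[g]\le\omega(A^2+2Z)+e^{78\sigma}B^2.\tag{2.6}
$$

It remains to compare $B^2$ with $W$. Write $W=W_1+W_2$, according to whether $|g_2|\le1$ or $|g_2|>1$. The set $\{g_2\ne0\}$ has measure $\mu\le144A^2$, so (2.5) gives $\mu+W\le CE$. By Hölder's inequality and convexity,

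$$
B^2\le\big(\mu^{\sigma/2}W_1^{m/2}+W_2\big)^{2/m}\le2^{\sigma/m}\big(\mu^{\sigma/m}W_1+W_2^{\sigma/m}W_2\big)\le(CE)^{\sigma/m}W.
$$

If $CE\le e^{-164}$, then $B^2\le e^{-82\sigma}W$. The claim now follows from (2.5) and (2.6).

*Case (ii).* Here $m\le\frac43$ and $\sigma\ge\frac23$. By (2.2) and (2.4),

$$
K[\Pi^\perp g_1]\le\tfrac79\lambda A^2\le\tfrac79\cdot\tfrac{13}{12}E\le(0.92)^2E.
$$

Let $x=10pE$, which we may assume to be less than $1/e$. Then (2.4) gives

$$
\|g_2\|_1\le x,\qquad\|g_2\|_m^m\le\|g_2\|_1+W\le x.
$$

Let $h$ be the positive or the negative part of $g_2$. Using (2.1) and $\frac2m-1\ge\frac12$,

$$
K[\Pi^\perp h]\le K[h-\bar h]\le\|h\|_m^2-\bar h^2\le2\sqrt x\,\Big(\int(h^m-h)+\bar h-\bar h^m\Big).
$$

We have $\bar h-\bar h^m\le\lambda x\log\frac1x\le14E\log\frac1x$. Also, $t^m-t\le2\psi(t)$ for all $t\ge0$. This is trivial for $t\le1$. For $t\ge1$ it follows by comparing the values and first derivatives at $1$, and the second derivatives on $[1,\infty)$. Since $h\le|g|$, we infer that $\int(h^m-h)\le2E$. Thus

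$$
K[\Pi^\perp h]\le2\sqrt x\,\big(2+14\log\tfrac1x\big)E\le10^{-4}E,
$$

provided that $\varepsilon_1$ is small enough. As $g=\Pi^\perp g$, the triangle inequality gives $K[g]\le(0.94)^2E\le\frac{11}{12}E$.

*Case (iii).* Let $\tilde p=p/L\ge4$, $\tilde m=\tilde p'$ and $M=e^{\tilde p-1}$, so that $M^{\tilde m-1}=e$. We split $f=f_1+f_2$, where $f_1$ is the truncation of $f$ to $[0,M]$. For $0<t\le M$,

$$
\frac{\Phi_{\tilde m}''(t-1)}{\Phi_m''(t-1)}=\frac{\tilde m(\tilde m-1)}{m(m-1)}\,t^{\tilde m-m}\le\frac{16e}9L\le5L.
$$

Since $\Phi_m(f_1-1)\le\Phi_m(g)$, (2.3) gives $\int\Phi_{\tilde m}(f_1-1)\le5LE$. We may assume that $5LE\le1$. Setting $y=\bar f_1\le\|f\|_m\le\sqrt2$, we find

$$
\|f_1\|_{\tilde m}^{\tilde m}\le1+\tilde m(y-1)+5LE\le y^{\tilde m}+5LE\le3.
$$

The function $t^{2/\tilde m}$ is $6$-Lipschitz on $[0,3]$. Hence $\tilde K[f_1-y]\le\|f_1\|_{\tilde m}^2-y^2\le30LE$, and by hypothesis

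$$
K[\Pi^\perp f_1]\le\frac{120}LE=\frac E{16}.
$$

We turn to $f_2$. Where $f<0$, we have $|f_2|^m\le\Phi_m(g)$. Where $f>M$, we have $\Phi_m(g)\ge f^m(1-mM^{1-m})$, and

$$
\log(mM^{1-m})\le-\frac{\tilde p-2}{p-1}\le-\frac1{2L}.
$$

So $|f_2|^m\le4L\,\Phi_m(g)$ everywhere. It follows that $K[f_2]\le(4LE)^{3/2}\le E/16$ if $\varepsilon_1$ is small enough. As $g=\Pi^\perp f_1+\Pi^\perp f_2$, we conclude that $K[g]\le E/4$. $\square$

## 3. Notation and preliminaries

We attach to $\mathbb G$ an integer $N$, a sphere $S$ with its uniform probability measure, and a function $\varrho$, as follows.

| $\mathbb G$ | $N$ | $S$ | $\varrho(\zeta,\eta)$ |
|---|---|---|---|
| $\mathbb H^n$ | $n+1$ | unit sphere of $\mathbb C^N$ | $\lvert1-\zeta\cdot\bar\eta\rvert$ |
| $\mathbb R^n$ | $n$ | unit sphere of $\mathbb R^{N+1}$ | $\lvert\zeta-\eta\rvert$ |

The real coordinates of $\zeta\in S$ are denoted $\xi_1,\dots,\xi_\nu$. We keep the notation $m,\lambda,\sigma$ of the previous section and set $a=N/p\in(0,N/2)$. Then

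$$
\lambda=\frac a{N-a},\qquad\sigma=\frac{N-2a}{N-a}=\frac{4s}{Q+2s},\qquad\frac{2s}Q<\sigma<\frac{4s}Q.\tag{3.1}
$$

Let $K$ be the operator with kernel $\varrho^{-2a}$, normalized so that $K1=1$.

The compactification $P\colon\mathbb G\to S$ is the inverse stereographic projection for $\mathbb R^n$. For $\mathbb H^n$, with group law $(z,t)(z',t')=(z+z',t+t'+2\operatorname{Im}z\cdot\bar z')$, it is the Cayley transform

$$
P(z,t)=\Big(\frac{2z}{1+|z|^2+it},\ \frac{1-|z|^2-it}{1+|z|^2+it}\Big).
$$

If $J_P$ denotes the Jacobian of $P$, then $|x^{-1}y|^{2s-Q}$ is a constant multiple of

$$
J_P(x)^{1/p}\,\varrho(Px,Py)^{-2a}\,J_P(y)^{1/p};
$$

see [FL12a, Appendix A] and [FL12b]. The substitution $f\mapsto J_P^{1/m}f\circ P$ is an isometry of $L^m(S)$ onto $L^m(\mathbb G)$. It carries $K[\cdot]$ to $\mathcal C^{-1}I[\cdot]$, and the constant $1$ to an extremizer. From now on we work on $S$, where the theorems of Lieb and of Frank and Lieb state that

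$$
\delta(f):=\|f\|_m^2-K[f]\ge0,\tag{3.2}
$$

with equality exactly on

$$
\mathbf M_*=\{tJ_w^{1/m}:t\in\mathbb R,\ |w|<1\},\qquad J_w(\zeta)=\Big(\frac{1-|w|^2}{\varrho(\zeta,w)^2}\Big)^N.
$$

We now diagonalize $K$. In the Heisenberg case, let $\mathcal H_{j,k}$ be the space of complex spherical harmonics of bidegree $(j,k)$. For $\alpha+\beta<N$, the kernel $(1-\zeta\cdot\bar\eta)^{-\alpha}(1-\bar\zeta\cdot\eta)^{-\beta}$ acts on $\mathcal H_{j,k}$ as multiplication by

$$
\sum_{i\ge0}\frac{(\alpha)_{j+i}(\beta)_{k+i}}{i!\,(N)_{j+k+i}}=\frac{\Gamma(N)\Gamma(N-\alpha-\beta)\,(\alpha)_j(\beta)_k}{\Gamma(N-\beta+j)\,\Gamma(N-\alpha+k)},\tag{3.3}
$$

where $(\alpha)_j=\alpha(\alpha+1)\cdots(\alpha+j-1)$.

To check this classical formula, it suffices by Schur's lemma to apply the kernel to $\eta_1^j\bar\eta_2^k$. Replace $\zeta$ by $t\zeta$ with $t<1$, and expand both factors in binomial series. Wick's formula gives

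$$
\int(\zeta\cdot\bar\eta)^{j+i}(\bar\zeta\cdot\eta)^{k+i}\,\eta_1^j\bar\eta_2^k\,d\eta=\frac{(j+i)!\,(k+i)!}{i!\,(N)_{j+k+i}}\,\zeta_1^j\bar\zeta_2^k,
$$

and all other terms vanish. Letting $t\to1$ and using Gauss's summation theorem, we obtain (3.3).

In the Euclidean case, for $-1<\alpha<N/2$, the kernel $(1-\zeta\cdot\eta)^{-\alpha}$ acts on the harmonics of degree $\ell$ as multiplication by

$$
c_N\,2^{-\alpha}\,\frac{\Gamma(N/2-\alpha)\,(\alpha)_\ell}{\Gamma(N-\alpha+\ell)},\tag{3.4}
$$

with $c_N>0$ depending only on $N$; see [FL12b].

Consequently, the eigenvalues of $K$ are $\lambda_j\lambda_k$ in the first case and $\lambda_\ell$ in the second, where

$$
\lambda_j=\prod_{i=0}^{j-1}\frac{a+i}{N-a+i}.
$$

In particular, $K$ is admissible for $p$.

Let $\Pi$ be the projection onto the span of $1,\xi_1,\dots,\xi_\nu$. We have $\lambda_1=\lambda$ and $\lambda_1^2\le\lambda_2$. So the largest eigenvalue of $K$ on the range of $\Pi^\perp$ is

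$$
\lambda_2=\lambda(1-\kappa),\qquad\kappa=\frac{N-2a}{N-a+1}\in\Big[\frac\sigma3,\sigma\Big].\tag{3.5}
$$

Thus (2.2) holds.

Suppose that $a\ge1$ and $p\ge4L$, and let $\tilde K$ be the operator with parameter $La$ in place of $a$. The $i$-th factor of $\lambda_j$ is at most $\frac{a+i}{La+i}$ times the corresponding factor for $\tilde K$. This ratio never exceeds $1$, and it is at most $2/L$ for $i=0,1$. Every eigenvalue on the range of $\Pi^\perp$ contains at least two factors with $i\le1$. Hence the hypothesis on $\tilde K$ in Proposition 2.1(iii) is satisfied.

The next lemma is a quantitative form of the key inequality of [FL12a, FL12b].

**Lemma 3.1.** *Let $\chi=\sigma/(2\max\{a,1\})$. For all $f\in L^m(S)$,*

$$
\sum_{i=1}^\nu K[\xi_if]\ge\lambda K[f]+\chi K[f-\bar f].
$$

*Proof.* By density we may assume that $f\in L^2$. In the Heisenberg case, the left-hand side is the quadratic form whose kernel is that of $K$ multiplied by $\zeta\cdot\bar\eta=1-(1-\zeta\cdot\bar\eta)$. By (3.3) with $(\alpha,\beta)=(a,a)$ and $(a-1,a)$, it equals $\sum R_{jk}\lambda_j\lambda_k\|f_{jk}\|_2^2$, where $f_{jk}$ is the component of $f$ in $\mathcal H_{j,k}$ and

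$$
R_{jk}=1-\frac{a-1}{a-1+j}\cdot\frac{N-2a}{N-a+k}.
$$

The first fraction is understood to be $1$ when $j=0$. We have $R_{0k}\ge1-\sigma=\lambda$, while for $j\ge1$

$$
R_{jk}\ge1-\frac{(a-1)_+}a\,\sigma=\lambda+2\chi.
$$

Since $f$ is real, $\|f_{jk}\|_2=\|f_{kj}\|_2$. So the terms with $j\ge1$ carry at least half of $K[f-\bar f]$, and the claim follows.

In the Euclidean case, (3.4) shows that the eigenvalue $\lambda_\ell$ is multiplied by $R_{\ell\ell}$, and the same bounds apply. $\square$

We end the section with the symmetries. The functions $J_w$ are the Jacobians of the CR, respectively conformal, automorphisms $\gamma$ of $S$. The maps $f\mapsto J_\gamma^{1/m}f\circ\gamma$ preserve $\|f\|_m$, $K[f]$ and $\mathbf M_*$. In particular, $K[J_w^{1/m}]=1$ and $KJ_w^{1/m}=J_w^{1/p}$. We define

$$
\Theta(f)=\sup_{|w|<1}\Big|\int fJ_w^{1/p}\Big|,\qquad D(f)=\inf_{h\in\mathbf M_*}K[f-h]=K[f]-\Theta(f)^2,
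$$

and

$$
E(f)=\|f\|_m^2-\Theta(f)^2=\delta(f)+D(f).\tag{3.6}
$$

These quantities are invariant under the symmetries, and $\Theta$ is a seminorm bounded by $\|\cdot\|_m$. We will use two different normalizations.

**(N1)** *After a symmetry, $|\bar f|=\Theta(f)$ and $\Pi f=\bar f$.* This is clear if $\Theta(f)=0$, by the differentiation below. Otherwise the supremum is attained, because $J_w^{1/p}\rightharpoonup0$ in $L^p$ as $|w|\to1$, and we can move the maximum point to $w=0$. The gradient of $J_w^{1/p}$ at $w=0$ is $2a(\xi_1,\dots,\xi_\nu)$, so $\int\xi_if=0$ for all $i$.

**(N2)** *After a symmetry, $\int\xi_i|f|^m=0$ for all $i$.* This is Hersch's centre of mass lemma; see [FL12a, Appendix B] and [FL12b]. We call such an $f$ *balanced*.

## 4. Proof of a refined inequality on the sphere

Both theorems of the introduction will be deduced from the following one.

**Theorem 4.1.** *There is an absolute constant $c\in(0,1)$ such that $\delta(f)\ge c\,\sigma E(f)$ for all $f\in L^m(S)$.*

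We set $\varepsilon_0=\varepsilon_1/(8L)$ and

$$
r=\begin{cases}\varepsilon_0&\text{if }a\ge1\text{ or }p\le4,\\ \varepsilon_0/p&\text{if }a<1\text{ and }p>4.\end{cases}
$$

**Lemma 4.2.** *If $E(f)\le r\|f\|_m^2$, then $\delta(f)\ge\frac\sigma{12}E(f)$.*

*Proof.* We may assume that $f\ne0$, so that $\Theta(f)>0$. By (N1) and homogeneity, we may assume that $f=1+g$ with $\Pi g=0$ and $\Theta(f)=1$. Then

$$
E(f)=\|f\|_m^2-1\le2r,\qquad\delta(f)=E(f)-K[g].
$$

We apply Proposition 2.1. Case (i) applies if $p\le4$, case (iii) if $p\ge4L$ and $a\ge1$, and case (ii) otherwise. $\square$

For a functional $F$ on $L^m(S)$ and $0<\tau\le\frac12$, we write

$$
\Delta_\tau F(f)=\frac12\sum_{i=1}^\nu\sum_\pm\Big(F\big((1\pm\tau\xi_i)f\big)-F(f)\Big).
$$

**Lemma 4.3.** *If $f$ is balanced and $h\in L^m(S)$, then*

$$
\Delta_\tau\|\cdot\|_m^2\,(f)\le(\lambda\tau^2+C_\nu\tau^3)\|f\|_m^2,\qquad\Delta_\tau K[\,\cdot-h](f)=\tau^2\sum_iK[\xi_if].
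$$

*Moreover, $\sum_iK[\xi_if]\ge\lambda K[f]+\chi D(f)$.*

*Proof.* We may assume that $\|f\|_m=1$. Since $f$ is balanced, Taylor's formula gives

$$
\|(1\pm\tau\xi_i)f\|_m^2=1+(m-1)\tau^2\int\xi_i^2|f|^m+O(\tau^3).
$$

Summing and using $\sum\xi_i^2=1$, we obtain the first assertion. The second is the parallelogram identity. The third follows from Lemma 3.1, as $K[f-\bar f]\ge D(f)$. $\square$

The constant $C_\nu$ depends on the dimension, but it will disappear when we let $\tau\to0$.

*Proof of Theorem 4.1.* We distinguish the two values of $r$.

*Step 1: $r=\varepsilon_0$.* Consider

$$
b=\inf\{\delta(f):\|f\|_m=1,\ E(f)\ge r/2\}.
$$

We claim that $b\ge\sigma r/24$. Since $E(f)\le\|f\|_m^2$, this claim and Lemma 4.2 prove the theorem with $c=\varepsilon_0/24$.

Suppose that $b<\sigma r/24$, and let $(f_l)$ be a minimizing sequence. By (N2), we can take each $f_l$ to be balanced. For large $l$ we have $\delta(f_l)<\sigma r/24$, so Lemma 4.2 forces

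$$
E(f_l)>r.\tag{4.1}
$$

The function $E$ is Lipschitz on bounded sets, and $\|\tau\xi_if_l\|_m\le\tau$. Hence, for all $\tau$ below a threshold independent of $l$, the normalized multiples of $(1\pm\tau\xi_i)f_l$ also satisfy the constraint $E\ge r/2$.

The functional $F=\delta-b\|\cdot\|_m^2$ is therefore nonnegative at $(1\pm\tau\xi_i)f_l$, while $F(f_l)\to0$. By Lemma 4.3,

$$
-o(1)\le\Delta_\tau F(f_l)\le\tau^2\big(\lambda F(f_l)-\chi D(f_l)\big)+C_\nu\tau^3.
$$

Letting $l\to\infty$ and then $\tau\to0$, we find that $D(f_l)\to0$. By (3.6), $E(f_l)\to b<r$, which contradicts (4.1).

*Step 2: $r=\varepsilon_0/p$.* The previous argument would now lose a factor $p$, so we replace the constraint with a penalty. This is in the spirit of the selection principle of Cicalese and Leonardi [CL12]. In the present range, $\chi\ge\frac13$ and $\lambda\le\frac4{3p}$.

Let $\theta=\varepsilon_0/160$ and fix $h$ with $\|h\|_m=1$. We will prove that $\delta(h)\ge\theta E(h)/6$ whenever $E(h)>r$. Together with Lemma 4.2, this gives the theorem with $c=\varepsilon_0/960$. Since $E(h)\le1$, we may assume that $\delta(h)\le\theta$.

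Consider the nonnegative functional

$$
F(f)=\delta(f)+\theta K[f-h],\qquad f\in L^m(S),
$$

and a minimizing sequence $(f_l)$ with $F(f_l)\le F(h)=\delta(h)$. Then

$$
\delta(f_l)\le\theta,\qquad K[f_l-h]\le\delta(h)/\theta\le1,\tag{4.2}
$$

and so $K[f_l]\le4$ and $\|f_l\|_m^2\le5$.

For each $l$, we apply to both $f_l$ and $h$ a symmetry that balances $f_l$. This changes neither the infimum of $F$ nor any of the quantities above. Lemma 4.3 then gives

$$
-o(1)\le\tau^2\Big(\lambda\|f_l\|_m^2-(1-\theta)\big(\lambda K[f_l]+\chi D(f_l)\big)\Big)+5C_\nu\tau^3.
$$

We have $\|f_l\|_m^2-(1-\theta)K[f_l]=\delta(f_l)+\theta K[f_l]\le5\theta$. Letting $l\to\infty$ and then $\tau\to0$, we obtain

$$
\limsup_{l\to\infty}D(f_l)\le\frac{5\lambda\theta}{(1-\theta)\chi}\le\frac{40\,\theta}p.
$$

By the triangle inequality, $D(h)\le2D(f_l)+2K[f_l-h]$. Using (3.6) and (4.2), we conclude that

$$
E(h)\le\frac{3\,\delta(h)}\theta+\frac{80\,\theta}p=\frac{3\,\delta(h)}\theta+\frac r2.
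$$

If $E(h)>r$, this implies $\delta(h)\ge\theta E(h)/6$, as required. $\square$

## 5. Proof of Theorems 1.1 and 1.2

In this section, $c$ is the constant of Theorem 4.1.

*Proof of Theorem 1.2.* We normalize $f$ as in (N1). The convexity inequality of Ricard and Xu [RX16] states that

$$
\|f\|_m^2\ge\bar f^2+(m-1)\|f-\bar f\|_m^2,\qquad1<m\le2.
$$

Thus $E(f)\ge\lambda\inf_{h\in\mathbf M_*}\|f-h\|_m^2$. It remains to apply Theorem 4.1 and to note that

$$
\sigma\lambda=\frac{4s(Q-2s)}{(Q+2s)^2}\ge\frac{s(Q-2s)}{Q^2}.\qquad\square
$$

*Proof of Theorem 1.1.* Under the substitution $u\mapsto J_P^{1/p}u\circ P$, the form $\mathcal S^{-1}\|\cdot\|_{\dot H^s}^2$ corresponds to $\mathcal A[u]=\int uK^{-1}u$ on $S$. The set $\mathbf M$ corresponds to $K\mathbf M_*$. After dividing the inequalities by $\mathcal S$, we may measure distances with $\mathcal A$, and then

$$
\mathrm d(u,\mathbf M)^2=\mathcal A[u]-\sup_{|w|<1}\Big(\int uJ_w^{1/m}\Big)^2.\tag{5.1}
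$$

The upper bound follows from (5.1) and Hölder's inequality. It is also a case of [Neg18, Proposition 2.1].

For the lower bound we use Carlen's duality argument [Car17]. Given $u\ne0$, let $f=\|u\|_p^{2-p}|u|^{p-2}u$, so that $\|f\|_m^2=\int uf=\|u\|_p^2$. Completing the square and applying Theorem 4.1,

$$
\mathcal A[u]-\|u\|_p^2=\mathcal A[u-Kf]+\delta(f)\ge\mathcal A[u-Kf]+c\,\sigma D(f).
$$

Now $D(f)=\mathrm d(Kf,\mathbf M)^2$. By the triangle inequality and (3.1), the right-hand side is at least

$$
\frac{c\,\sigma}2\,\mathrm d(u,\mathbf M)^2\ge c\,\frac sQ\,\mathrm d(u,\mathbf M)^2.
$$

For the last assertion we recall the argument of [CFW13, LZ15]. Let $Y$ be a real eigenfunction of $K$ of degree two with eigenvalue $\lambda_2$, and let $u=1+tY$. There are positive constants $c',C'$, depending on $n$, $s$ and $Y$, such that for all $|w|<1$

$$
\int J_w^{1/m}=1-\tfrac12K[J_w^{1/m}-1]\le1-c'|w|^2,\qquad\Big|\int YJ_w^{1/m}\Big|\le C'|w|^2.
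$$

Near $w=0$ both bounds follow from Taylor's formula, as $\Pi Y=0$. Elsewhere they hold because $\int J_w^{1/m}$ is continuous, smaller than $1$, and tends to $0$ as $|w|\to1$.

For small $t$, the supremum in (5.1) is therefore attained at $w=0$, and $\mathrm d(u,\mathbf M)^2=t^2\|Y\|_2^2/\lambda_2$. On the other hand, $\|u\|_p^2=1+t^2\|Y\|_2^2/\lambda+O(t^3)$. By (3.5) and (3.1),

$$
\lim_{t\to0}\frac{\mathcal A[u]-\|u\|_p^2}{\mathrm d(u,\mathbf M)^2}=1-\frac{\lambda_2}\lambda=\kappa<\frac{4s}Q.\qquad\square
$$

Since Theorem 4.1 is uniform in $p$, it survives the limit $p\to\infty$. This sharpens the logarithmic Hardy–Littlewood–Sobolev inequality of Branson, Fontana and Morpurgo [BFM13], with a relative entropy as the remainder and a constant independent of the dimension.

**Corollary 5.1.** *For every $n\ge1$ and every bounded probability density $f$ on the unit sphere of $\mathbb C^{n+1}$,*

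$$
\int f\log f-(n+1)\iint f(\zeta)f(\eta)\log\frac1{|1-\zeta\cdot\bar\eta|}\ge c\inf_{|w|<1}\int f\log\frac f{J_w}.
$$

*Proof.* We let $p\to\infty$, so that $\sigma\to1$. By (3.3), the mean of $\varrho^{-2a}$ is $1+O(a^2)$. Hence

$$
\|f\|_m^2=1+\frac2p\int f\log f+o\Big(\frac1p\Big),\qquad K[f]=1+\frac{2N}p\iint f(\zeta)f(\eta)\log\frac1\varrho+o\Big(\frac1p\Big).
$$

Let $\ell_w=\max\{\log J_w,-1\}$. Since $\int e^{\ell_w}\le2$, we have

$$
\int fJ_w^{1/p}\le1+\frac1p\int f\ell_w+O(p^{-2}),
$$

uniformly in $w$. Moreover, $\int f\ell_w\to-1$ as $|w|\to1$. So, for large $p$, the supremum defining $\Theta(f)\ge1$ may be restricted to a fixed compact ball. Expanding uniformly on that ball,

$$
\Theta(f)^2\le1+\frac2p\sup_{|w|<1}\int f\log J_w+o\Big(\frac1p\Big).
$$

We multiply the inequality of Theorem 4.1 by $p/2$ and pass to the limit. $\square$

**Remark 5.2.** Theorem 1.1 shows that the optimal global constant is comparable, with absolute constants, to the spectral gap $\kappa$. The latter equals $\frac{2s}{n+s+3}$ on $\mathbb H^n$ and $\frac{4s}{n+2s+2}$ on $\mathbb R^n$. We do not determine the optimal constant exactly. On $\mathbb R^n$ with $n\ge2$, König [Kön23] has shown that it is strictly smaller than $\kappa$. Our $c$ can be computed from the proof, but it is very small, and we have not tried to improve it.
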